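# Ohm's law, universal conductance fluctuations and one-parameter scaling for the block Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the transport theory of disordered wires from a random Hamiltonian at fixed disorder strength. The wire is the one-dimensional block Anderson model with $N$ orbitals and $L$ sites, in any of the three symmetry classes $\beta=1,2,4$. Ohm's law holds with an explicit mean free path $\ell$ and an error of order one, uniformly in $N$ and $L$. Throughout the metallic regime $1\ll L\ll N$, the error is asymptotically Gaussian with mean $(\beta-2)/(3\beta)$ and variance $2/(15\beta)$. For $L\asymp N$, the transmission eigenvalues converge to the thick-wire limit of the DMPK process. The inverse of the smallest Lyapunov exponent is asymptotic to $\beta N\ell$.

## 1. Introduction

### 1.1 The model

Fix $\beta\in\{1,2,4\}$ and $\lambda>0$. Let $V_1,V_2,\dots$ be independent $N\times N$ GOE, GUE or GSE matrices whose diagonal entries have variance $2/(\beta N)$. For $\beta=4$ we use the $2N\times2N$ complex representation, let $\operatorname{tr}$ be half the trace, and count each Kramers pair once. The block Anderson model, which goes back to Wegner [23], is

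$$(H\psi)_x=\psi_{x-1}+\psi_{x+1}+\lambda V_x\psi_x,\qquad 1\le x\le L,\quad \psi_0=\psi_{L+1}=0 .$$

Let $E_*=\min_{0<x<1}\big(x+x^{-1}+\lambda^2x/(1-x^2)\big)>2$, and fix an energy $|E|<E_*$. This range is the whole bulk of the spectrum. The equation

$$E+\zeta+\zeta^{-1}+\lambda^2m=0,\qquad m=\frac{\zeta}{1-\zeta^2},\tag{1.1}$$

is a real quartic in $\zeta$ with exactly two real roots, both simple. It therefore has exactly one root $\zeta$ in the upper half-plane $\mathbb C_+$. This root satisfies $m\in\mathbb C_+$ and $|\zeta|<1$. Define the *mean free path*

$$\ell=\frac{4\sin^2(\arg\zeta)}{\lambda^2}.$$

Attach two leads with fixed self-energies $\sigma_1,\sigma_2\in\mathbb C_+$, and put $\gamma_j=\operatorname{Im}\sigma_j$. For example, if $|E|<2$, continuing the chain without disorder gives $\sigma_j=(-E+i\sqrt{4-E^2})/2$. Let $P_x$ be the projection onto site $x$, and let

$$G=(H-E-\sigma_1P_1-\sigma_2P_L)^{-1}.$$

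The *transmission eigenvalues* $1\ge T_1\ge\dots\ge T_N>0$ are the eigenvalues of $4\gamma_1\gamma_2\,G_{L1}^*G_{L1}$. The Landauer conductance is $g=\sum_iT_i$.

The theory of Dorokhov [7] and Mello, Pereyra and Kumar [15] replaces this system by the DMPK diffusion

$$dT_i=2T_i\sqrt{\frac{1-T_i}{\beta}}\,dW_i+\Big(-\frac2\beta T_i^2+\sum_{j\ne i}\frac{2T_iT_j(1-T_i)}{T_i-T_j}\Big)d\tau .\tag{1.2}$$

Put $\kappa=2/\beta-1$. The usual DMPK length $s$ is $N+\kappa$ times the elapsed time.

We use the following result of Butz [6]. For real $\beta\ge1$, equation (1.2) has a unique strong solution from any point of the chamber $1>T_1>\dots>T_N>0$, and also from $(1,\dots,1)$. The solution lies in the chamber at all later times.

### 1.2 Previous results

The predictions of physics are reviewed in [4]. They include Ohm's law with its weak localization correction, universal conductance fluctuations [14, 16], Dorokhov's bimodal law, a universal crossover at $L\asymp N\ell$ [5], and the localization length $\beta N\ell$ [7, 9].

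The rigorous results on conductance that we know concern the DMPK equation or a limit of vanishing disorder.

* Bachmann and De Roeck [2] and Bachmann, Butz and De Roeck [3] obtained diffusions of DMPK type from Hamiltonians in a weak-coupling limit. The paper [3] proves Ohm's law for (1.2) and states universal conductance fluctuations for (1.2) as its Conjecture 2.
* Wang and Yao [22] proved Ohm's law and a central limit theorem for a biorthogonal approximation to (1.2) with $\beta=2$. They obtain the variance $1/15$ by letting $N\to\infty$ first and $s\to\infty$ afterwards.
* Wang and Wolfs [21] used the determinantal solution of (1.2) for $\beta=2$. They proved $\operatorname{Var}g\to1/15$ for all $1\ll s\ll N$ and found the local statistics, including those for $s\asymp N$.

For the Hamiltonian itself, the order of the localization length is known. Drogin [8] proved that the gaps between Lyapunov exponents are at least $c/N$ for GOE blocks. Yin [25], building on [24], proved that bulk eigenvectors have localization length $N^{1+o(1)}$ sites for GUE blocks. For other models, Ghosal and Remy [10] found the critical spectral statistics of complex Gaussian band matrices, and Grabsch [11] computed the Lyapunov spectrum of a continuum multichannel wire.

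### 1.3 New results

Throughout, $\beta,\lambda,E,\sigma_1,\sigma_2$ are fixed. Constants may depend on them, but not on $N$ or $L$.

**Theorem 1 (Ohm's law).** The deterministic numbers $\mathcal R_L>0$ defined in (2.4) do not depend on $N$ or $\beta$. They satisfy $\mathcal R_L=L/\ell+O(1)$, and for every $p\ge1$,

$$\sup_{N,L\ge1}\mathbb E\,|g-N/\mathcal R_L|^p<\infty .$$

**Theorem 2 (metallic regime).** Let $L\to\infty$ and $L/N\to0$, at any rates. Then

$$g-\frac N{\mathcal R_L}\ \longrightarrow\ \mathcal N\Big(\frac{\beta-2}{3\beta},\ \frac2{15\beta}\Big)$$

in distribution and with all moments. For every continuous $f$ on $[0,1]$,

$$\frac1g\sum_iT_if(T_i)\longrightarrow\int_0^1\frac{f(T)\,dT}{2\sqrt{1-T}}\quad\text{in probability.}$$

In particular, the Fano factor $g^{-1}\sum_iT_i(1-T_i)$ tends to $1/3$.

**Theorem 3 (one-parameter scaling).** Let $\tau>0$, and regard configurations as elements of the sequence space $l^1$. As $N\to\infty$, the law at time $\tau$ of (1.2) started from $(1,\dots,1)$ converges to a law $\nu_{\beta,\tau}$. If $N\to\infty$ and $L/(N\ell)\to\tau$, the transmission eigenvalues of the block Anderson model converge in distribution in $l^1$ to the same law $\nu_{\beta,\tau}$.

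**Theorem 4 (localization length).** If $N\to\infty$ and $L/N\to\infty$, then

$$\frac{N\ell}{L}\log g\to-\frac2\beta\quad\text{in }L^1.$$

The smallest nonnegative Lyapunov exponent $\Lambda_N$ of the transfer matrices $\begin{pmatrix}E-\lambda V_x&-1\\1&0\end{pmatrix}$ satisfies

$$\Lambda_N^{-1}=(1+o(1))\,\beta N\ell\qquad(N\to\infty).$$

The same proofs give universal conductance fluctuations for the DMPK equation in every symmetry class.

**Corollary 5.** Let $\beta\ge1$ be real and start (1.2) from $(1,\dots,1)$. If $s\to\infty$ and $s/N\to0$, then $g-N/(1+s)$ converges to the Gaussian law of Theorem 2, in distribution and with all moments.

Our proofs use the Gaussian law of the blocks and the scalar form of the hopping. We make no claim about other entry distributions.

### 1.4 Method

We grow the wire one site at a time, switching on each potential as a Brownian motion. The part not yet built is replaced by a scalar absorbing self-energy $w(t)$, chosen to make the left reflection matrix $R$ almost a martingale. By the Ward identity, the covariation of $R$ with $R^*$ is then exactly that of DMPK theory.

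Every remaining term contains a derivative of $R$ in $w$. These derivatives are small because the backward flow of $w$ contracts exponentially. All Green function blocks that we estimate are deterministically bounded, so the argument works at every length.

Several ingredients are borrowed. Stochastic characteristics originate in Pastur's equation [17]; see [20, 24]. Bounding a stability operator by a Ward identity follows [1]. The DMPK moment equations are those of [16]. Section 7 adapts comparison and collision arguments from [6, 12]. For stochastic calculus we refer to [18].

## 2. The deterministic flow

**Lemma 2.1.** Let $z,w,m_1,\dots,m_n\in\mathbb C_+$, let $\mathsf h$ be the adjacency matrix of the path $\{1,\dots,n\}$, and put

$$\mathsf M=\big(\mathsf h-E-\lambda^2\operatorname{diag}(m_x)-zP_1-wP_n\big)^{-1}.$$

Suppose that $\mathsf M_{xx}=m_x$ for all $x$. Then, with $d(y)=\min(y,n+1-y)$,

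$$\big|\mathsf M_{xy}-m(-\zeta)^{|x-y|}\big|\le Ce^{-cd(y)},$$

where $C,c>0$ do not depend on $n,z,w$.

*Proof.* By (1.1), $\mathsf M^0_{xy}=m(-\zeta)^{|x-y|}$ is a matrix of the same kind, with $m_x=m$ and $z=w=\zeta$.

Let $F_{xy}=\lambda^2|\mathsf M_{xy}|^2$, and define $F^0$ likewise. Taking the imaginary part of $\mathsf M$ gives

$$\sum_yF_{xy}\operatorname{Im}m_y\le\operatorname{Im}m_x.$$

Since $F$ is symmetric, Schur's test gives $\|F\|\le1$. Likewise $\|F^0\|\le1$. In particular $|\mathsf M_{xy}|\le1/\lambda$, which settles $n=1$. For $n\ge2$, the equation $\mathsf M_{x2}-(E+\lambda^2m_1+z)\mathsf M_{x1}=\delta_{x1}$ gives $|z\mathsf M_{x1}|\le C$. Similarly $|w\mathsf M_{xn}|\le C$.

Put $\Delta_x=m_x-m$. The resolvent identity reads

$$\mathsf M-\mathsf M^0=\mathsf M\big(\lambda^2\operatorname{diag}\Delta+(z-\zeta)P_1+(w-\zeta)P_n\big)\mathsf M^0.\tag{2.1}$$

Its diagonal is $(1-S)\Delta=f$, where $S_{xy}=\lambda^2\mathsf M_{xy}\mathsf M^0_{xy}$ and $|f_x|\le C|\zeta|^{d(x)}$. The matrix $S$ is complex symmetric, and

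$$|S_{xy}|\le\tfrac12(F+F^0)_{xy},\qquad \operatorname{Re}S_{xx}=\tfrac12(F+F^0)_{xx}-\tfrac12\lambda^2|m_x-\bar m|^2 .$$

Hence $\operatorname{Re}\langle u,(1-S)u\rangle\ge\frac12\lambda^2(\operatorname{Im}m)^2\|u\|^2$ for every $u$.

Since $|S_{xy}|\le C|\zeta|^{|x-y|}$, conjugation by $\operatorname{diag}(e^{cd(x)})$ changes $S$ by $O(c)$ in norm. For small $c$, the conjugate of $1-S$ therefore has a bounded inverse. This gives $|\Delta_x|\le Ce^{-cd(x)}$. Inserting this bound in (2.1) proves the lemma. ∎

Let $\mathcal S$ be the set of holomorphic functions $\mu$ on $\mathbb C_+$ with

$$\operatorname{Im}\mu(w)>|\mu(w)|^2\operatorname{Im}w.$$

Equivalently, $\mu(w)=-1/(E+w+z(w))$ with $\operatorname{Im}z>0$. The set $\mathcal S$ is convex, and its elements satisfy $|\mu(w)|<1/\operatorname{Im}w$. We need two maps from $\mathcal S$ to itself.

For $s\in[0,1]$, let $\Phi_s\mu(w)$ be the solution $u\in\mathbb C_+$ of Pastur's equation

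$$u=\mu(w+\lambda^2su).$$

The second iterate of the right side maps $\mathbb C_+$ into a compact subset. So the solution exists, is unique, and is an attracting fixed point. It is holomorphic in $w$ by the implicit function theorem, and $\Phi_s\mu\in\mathcal S$.

Next put

$$\iota(w)=-\frac1{E+w},\qquad \mathcal J\mu=\iota+\iota'\cdot(\mu\circ\iota).$$

In terms of $z$, the map $\mathcal J$ is $z\mapsto\iota\circ z\circ\iota$, so it preserves $\mathcal S$.

Site $x$ will occupy the time interval $[x-1,x]$. We count each integer time $x$ twice: $x^-$ is the end of site $x$, and $x^+$ is the start of site $x+1$. An *orbit* is a family $\mu_t\in\mathcal S$, starting at some time $y^+$, with

$$\mu_{x+s}=\Phi_s\mu_{x^+},\qquad \mu_{x^+}=\mathcal J\mu_{x^-}.$$

A *characteristic* of the orbit is a path $w(t)$ along which $\mu_t(w(t))$ is constant within each site, and which satisfies

$$\dot w=-\lambda^2\mu_t(w),\qquad w(x^-)=\iota(w(x^+)).\tag{2.2}$$

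By Pastur's equation, each terminal value $w(t)=w\in\mathbb C_+$ determines a characteristic at all earlier times $u$. Write $w(u)=\varphi_{u,t}(w)$. Each $\varphi_{u,t}$ is a holomorphic self-map of $\mathbb C_+$. Let $\|\cdot\|_{\mathcal K}$ denote the supremum norm on a set $\mathcal K$.

**Lemma 2.2.** For each compact $\mathcal K\subset\mathbb C_+$ there are a compact convex $\mathcal K'\subset\mathbb C_+$ and $C,c>0$ with the following properties.

(a) For every orbit and all $u\le t$, we have $\varphi_{u,t}(\mathcal K)\subset\mathcal K'$ and $\|\varphi_{u,t}'\|_{\mathcal K}\le Ce^{-c(t-u)}$.

(b) Any two orbits starting at $y^+$ satisfy

$$\|\mu_t-\tilde\mu_t\|_{\mathcal K}\le Ce^{-c(t-y)}\|\mu_{y^+}-\tilde\mu_{y^+}\|_{\mathcal K'}.$$

*Proof.* Label the complete sites in $[u,t]$ by $1,\dots,n$. Along a characteristic put

$$w_x=w(x^-),\qquad m_x=\mu_{x^-}(w_x),\qquad z_x=-m_x^{-1}-E-\lambda^2m_x-w_x .$$

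At the start of site $x$ the characteristic is at $w_x+\lambda^2m_x$, so $z_x\in\mathbb C_+$. By (2.2) and the description of $\mathcal J$,

$$w_x=\iota(w_{x+1}+\lambda^2m_{x+1}),\qquad z_{x+1}=\iota(z_x+\lambda^2m_x).$$

These are the continued fraction recursions for the matrix $\mathsf M$ of Lemma 2.1, with $z=z_1$ and $w=w_n$. Thus $\mathsf M_{xx}=m_x$ and $w_x=-\mathsf M_{x,x+1}/\mathsf M_{xx}$. The lemma gives a constant $d_0$ such that, whatever the terminal value in $\mathbb C_+$,

$$|w_x-\zeta|+|m_x-m|\le Ce^{-cd(x)}\le\tfrac12\operatorname{Im}\zeta\qquad\text{if }d(x)\ge d_0.\tag{2.3}$$

Following characteristics backwards for a bounded time sends a compact set into a compact set independent of the orbit. This holds because $\operatorname{Im}\mu>0$ and $|\mu(w)|<1/\operatorname{Im}w$. The time $u$ is within a bounded distance either of $t$ or of a later site covered by (2.3). This proves the first claim of (a).

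For the derivative, factor $\varphi_{u,t}$ at the end of the middle site. By (2.3) and Cauchy's estimate, the factor applied first has derivative $O(e^{-c(t-u)})$ on $\mathcal K$. The Schwarz–Pick lemma bounds the derivative of the other factor. It also covers bounded $t-u$.

For (b), start an orbit from $(1-\theta)\mu_{y^+}+\theta\tilde\mu_{y^+}$. Differentiating Pastur's equation and the definition of $\mathcal J$ gives

$$\partial_\theta\mu^\theta_t=\varphi_{y^+,t}'\cdot\big((\tilde\mu_{y^+}-\mu_{y^+})\circ\varphi_{y^+,t}\big),$$

where $\varphi$ belongs to the interpolated orbit. Apply (a) and integrate over $\theta\in[0,1]$. ∎

The *reference orbit* $\mu^\circ_t$ starts from $\mu^\circ_{0^+}(w)=-1/(E+w+\sigma_1)$. From now on, $w(t)$ is its characteristic with $w(L^-)=\sigma_2$, and $\eta(t)=\operatorname{Im}w(t)$. By Lemma 2.2, $w(t)$ stays in a fixed compact subset of $\mathbb C_+$. Define

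$$\mathcal R(t)=\frac{|E+\sigma_1+w(0^+)|^2}{4\gamma_1\eta(0^+)}+\int_0^t\frac{\lambda^2\,du}{4\eta(u)^2},\qquad\mathcal R_L=\mathcal R(L).\tag{2.4}$$

Then $\mathcal R(t)\asymp1+t$. By (1.1) and (2.3), the contribution of site $x$ to the integral is

$$\frac{\lambda^2}{4\operatorname{Im}w_x\,\operatorname{Im}(w_x+\lambda^2m_x)}=\frac1\ell+O\big(e^{-c\min(x,L+1-x)}\big).$$

Hence $\mathcal R_L=L/\ell+O(1)$.

## 3. Growing the wire

For $\beta=1$ let $X^\sharp=X^T$, and for $\beta=4$ let $X^\sharp=JX^TJ^{-1}$ be the quaternion dual. Put $X^{\rm s}=(X+X^\sharp)/2$. For $\beta=2$ we have $\kappa=0$; we then put $X^{\rm s}=X$ and ignore all statements about $\sharp$. Write $\|X\|_1=\operatorname{tr}|X|$ and $\|X\|_2^2=\operatorname{tr}X^*X$.

Realize each $V_x$ as the value at time $1$ of a matrix Brownian motion, with

$$dV\,X\,dV=\frac{\operatorname{tr}X+\kappa X^\sharp}N\,dt,\qquad\operatorname{tr}(X\,dV)\operatorname{tr}(Y\,dV)=\frac{2\operatorname{tr}(XY^{\rm s})}{\beta N}\,dt.\tag{3.1}$$

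At time $t=x-1+s$ in site $x$, let $H_t$ be the Hamiltonian on sites $1,\dots,x$ with potentials $V_1,\dots,V_{x-1},V_x(s)$. For $w\in\mathbb C_+$ set

$$G_t(w)=(H_t-E-\sigma_1P_1-wP_x)^{-1},\qquad A=G_{1x},\quad B=G_{x1},\quad K=G_{xx},$$

$$R_t(w)=1+2i\gamma_1G_{11},\qquad\mathfrak m_t(w)=N^{-1}\operatorname{tr}K .$$

The three-term recursion shows that $A$ and $B$ are invertible. We have $R^\sharp=R$, $K^\sharp=K$ and $A^\sharp=B$.

With $\Gamma=\gamma_1P_1+(\operatorname{Im}w)P_x$, the Ward identity is $\operatorname{Im}G=G^*\Gamma G=G\Gamma G^*$. It gives

$$1-R^*R=4\gamma_1(\operatorname{Im}w)B^*B,\qquad1-RR^*=4\gamma_1(\operatorname{Im}w)AA^*.\tag{3.2}$$

It also gives $\operatorname{Im}K=(\operatorname{Im}w)K^*K+\gamma_1A^*A$. Hence $\|K\|\le1/\operatorname{Im}w$ and $\mathfrak m_t\in\mathcal S$.

Primes denote derivatives in $w$. Since $G'=GP_xG$,

$$R'=2i\gamma_1AB,\qquad R''=4i\gamma_1AKB.\tag{3.3}$$

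At integer times, Schur's complement formula gives

$$R_{x^+}=R_{x^-}\circ\iota,\qquad\mathfrak m_{x^+}=\mathcal J\mathfrak m_{x^-}.\tag{3.4}$$

Within a site, at fixed $w$, Itô's formula and (3.1) give

$$dR=-2i\gamma_1\lambda A\,dV\,B+\lambda^2\Big(\mathfrak mR'+\frac\kappa{2N}R''\Big)dt,\tag{3.5}$$

$$d\mathfrak m=-\frac\lambda N\operatorname{tr}(K^2dV)+\lambda^2\Big(\mathfrak m\mathfrak m'+\frac\kappa{2N}\mathfrak m''\Big)dt.\tag{3.6}$$

**Lemma 3.1.** Let $q_t=N(\mathfrak m_t-\mu_t^\circ)$. For each compact $\mathcal K\subset\mathbb C_+$ and each $p\ge1$,

$$\sup_{N,t}\mathbb E\|q_t\|_{\mathcal K}^p<\infty.$$

*Proof.* First consider a single site. Condition on $V_1,\dots,V_x$, and put

$$u=\Phi_s\mathfrak m_{x^+}(w),\qquad\Delta(r)=\mathfrak m_{x+r}\big(w+\lambda^2(s-r)u\big)-u .$$

Then $\Delta(0)=0$. By (3.6), $\Delta$ has drift $\lambda^2(\mathfrak m'\Delta+\kappa\mathfrak m''/2N)$ and bracket density $O(N^{-2})$. Along this path $\|K\|\le1/\operatorname{Im}w$, so $\mathfrak m'$ and $\mathfrak m''$ are bounded.

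The Burkholder–Davis–Gundy and Gronwall inequalities give $\Delta(s)=O(1/N)$ in $L^p$, locally uniformly in $w$. Cauchy's formula then gives

$$\|\mathfrak m_{x+s}-\Phi_s\mathfrak m_{x^+}\|_{\mathcal K}=O(1/N)\quad\text{in }L^p.\tag{3.7}$$

Let $\mu^{(y)}$ be the orbit started from $\mathfrak m_{y^+}$ at time $y^+$, so that $\mu^{(0)}=\mu^\circ$. By (3.4) and (3.7), the difference $\mu^{(y)}-\mu^{(y-1)}$ at time $y^+$ is $O(1/N)$ in $L^p$ on $\mathcal K'$. By Lemma 2.2(b), at time $t$ it is $O(e^{-c(t-y)}/N)$ on $\mathcal K$. Sum over $y$, and use (3.7) for the last site. ∎

Let $v(t)$ be any characteristic of $\mu^\circ$. By (3.4), $R_t(v(t))$ is continuous at integer times. By (2.2) and (3.5),

$$d\,[R_t(v(t))]=-2i\gamma_1\lambda A\,dV\,B+\frac{\lambda^2}N\Big(qR'+\frac\kappa2R''\Big)dt,\tag{3.8}$$

with all terms evaluated at $v(t)$.

## 4. The DMPK hierarchy for the microscopic model

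Unless stated otherwise, we now evaluate everything at $w(t)$. Put

$$T=1-R^*R,\qquad p_k=\operatorname{tr}T^k,\qquad g=p_1,\qquad h=\min(1,g).$$

By (3.2), at time $L^-$ the eigenvalues of $T$ are the transmission eigenvalues. For $\beta=4$ they come in pairs at all times, because $RJ$ is antisymmetric.

We use the deterministic clock

$$\tau=\mathcal R(t)/N\in[\tau_0,\tau_*],\qquad\tau_0\asymp1/N,\qquad\tau_*=\mathcal R_L/N .$$

By (2.4) and (3.2), $g=1/\tau_0$ initially. With summation indices $i,j\ge1$, define

$$\Psi_k=k\sum_{i+j=k}p_ip_j-k\sum_{i+j=k+1}p_ip_j+\kappa k\big((k-1)p_k-kp_{k+1}\big),$$

$$\Gamma_{kl}=\frac{4kl}\beta(p_{k+l}-p_{k+l+1}).$$

In particular, $\Psi_1=-g^2-\kappa p_2$.

**Proposition 4.1.** There are continuous martingales $M_k$ such that

$$dp_k=(\Psi_k+e_k)\,d\tau+dM_k,\qquad d\langle M_k,M_l\rangle=(\Gamma_{kl}+e_{kl})\,d\tau.\tag{4.1}$$

For indices in any fixed finite range, there is an adapted process $\varepsilon\ge0$ with

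$$|e_1|\le\varepsilon g,\qquad|e_k|\le\varepsilon g^2h^{k-2}\ \ (k\ge2),\qquad|e_{kl}|\le\varepsilon gh^{k+l-1}.\tag{4.2}$$

For every $p\ge1$, this process satisfies:

* **(H1)** $\mathbb E\varepsilon^p$ is bounded uniformly in $N,L,\tau$.
* **(H2)** $\mathbb E\varepsilon^p\to0$ along every sequence of triples $(N,L,\tau)$ with $N\to\infty$ and $\tau/\tau_0\to\infty$.

The DMPK process (1.2), started from $(1,\dots,1)$ at time $\tau_0=1/N$, satisfies (4.1) with all errors equal to zero. This follows from Itô's formula.

### 4.1 Proof of (4.1), (4.2) and (H1)

Let $a=2\sqrt{\gamma_1\eta}\,A$ and $b=2\sqrt{\gamma_1\eta}\,B$. Then

$$T=b^*b,\qquad\tilde T:=1-RR^*=aa^*=T^\sharp,\qquad D:=ab=-2i\eta R'.$$

The martingale part of $dR$ is $-i(\lambda/2\eta)\,a\,dV\,b$, and $d\tau=\lambda^2dt/(4\eta^2N)$. So (3.1) gives

$$dR^*X\,dR=\big(\operatorname{tr}(X\tilde T)\,T+\kappa TX^\sharp T\big)d\tau,$$

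$$dR\,X\,dR=-\big(\operatorname{tr}(XD)\,D+\kappa DX^\sharp D\big)d\tau .$$

If $X^\sharp=X$ and $Y^\sharp=Y$, it also gives

$$\operatorname{tr}(X\,dR)\operatorname{tr}(Y\,dR^*)=\tfrac2\beta\operatorname{tr}(X\tilde TYT)\,d\tau,$$

$$\operatorname{tr}(X\,dR)\operatorname{tr}(Y\,dR)=-\tfrac2\beta\operatorname{tr}(XDYD)\,d\tau .$$

Put $X_k=T^{k-1}R^*=R^*\tilde T^{k-1}$, so that $X_k^\sharp=X_k$. Insert $dT=-R^*dR-dR^*R-dR^*dR$ into

$$dp_k=k\operatorname{tr}(T^{k-1}dT)+\frac k2\sum_{i+j=k}\operatorname{tr}(T^{i-1}dT\,T^{j-1}dT).$$

The term $dR^*dR$ in the first trace contributes the drift $-k(p_1p_k+\kappa p_{k+1})$. Since $RT^{j-1}R^*=\tilde T^{j-1}(1-\tilde T)$, the mixed terms in the sum contribute

$$k\sum_{i+j=k}\big(p_i(p_j-p_{j+1})+\kappa(p_k-p_{k+1})\big).$$

These two contributions add up to $\Psi_k$. The drift in (3.8) and the unmixed terms give

$$\begin{aligned}e_k={}&-8k\eta^2\operatorname{Re}\operatorname{tr}X_k\Big(qR'+\frac\kappa2R''\Big)\\&-k\sum_{i+j=k}\operatorname{Re}\big[\operatorname{tr}(X_iD)\operatorname{tr}(X_jD)+\kappa\operatorname{tr}(X_iDX_jD)\big].\end{aligned}$$

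The increment $dM_k$ is the martingale part of $-2k\operatorname{Re}\operatorname{tr}(X_k\,dR)$. We have $\operatorname{tr}(X_k\tilde TX_l^*T)=p_{k+l}-p_{k+l+1}$. This gives the bracket in (4.1), with

$$e_{kl}=-\frac{4kl}\beta\operatorname{Re}\operatorname{tr}(X_kDX_lD).$$

Now $\|X_k\|\le h^{k-1}$. By (3.2) and (3.3), $\|R'\|_1+\|R''\|_1\le Cg$ and $\|R'\|\le Ch$. Hence the quantities

$$\theta_0=\frac{\|R'\|_2^2}{gh},\qquad\theta_{kj}=\frac{|\operatorname{tr}X_kR^{(j)}|}{gh^{k-1}}\quad(j=1,2)\tag{4.3}$$

are bounded by constants. The bounds (4.2) hold with

$$\varepsilon=C(1+|q|)\Big(\theta_0+\sum_{k,j}\theta_{kj}\Big),$$

where the sum is finite. Lemma 3.1 gives (H1).

### 4.2 Proof of Theorem 1

Let $\delta=g-1/\tau$, so that $\delta(\tau_0)=0$. By (4.1),

$$d\delta=\big[-(g+\tau^{-1})\delta-\kappa p_2+e_1\big]d\tau+dM_1.\tag{4.4}$$

Put $Q=1+\varepsilon$. Both $|e_1-\kappa p_2|$ and the bracket density of $M_1$ are at most $CQg$. For even $p$, Itô's formula and Young's inequality bound the drift of $\delta^p$ by

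$$(g+\tau^{-1})(-\delta^p+CQ^p).$$

Since $g\ge0$, we have $\frac12(\tau^{-1}+|\delta|)\le g+\tau^{-1}\le2\tau^{-1}+|\delta|$. Using (H1) and Young's inequality again,

$$\frac d{d\tau}\mathbb E\delta^p\le\frac1\tau\Big(C-\frac12\mathbb E\delta^p\Big)+\Big(C-\frac14\mathbb E|\delta|^{p+1}\Big).$$

Both terms are negative once $\mathbb E\delta^p$ exceeds a constant. Therefore

$$\sup_{N,L,\tau}\mathbb E\,|g-1/\tau|^p<\infty.\tag{4.5}$$

Taking $\tau=\tau_*$ proves Theorem 1. ∎

### 4.3 Proof of (H2)

We return to the time variable $t$. Consider any sequence with $N\to\infty$, $t\to\infty$ and $t\le L$. By Lemma 3.1, it is enough to show that the bounded variables (4.3) tend to zero in probability.

Fix an integer $n$ and put $u=t-n$. Below, $O_P$ and $o_P$ may depend on $n$, but $C$ and $c$ do not.

*Step 1: $g$ is nearly constant on $[u,t]$.* By (4.5), $\mathbb Eg_s/N\to0$ uniformly for $s\in[u,t]$. Per unit of $t$, the process $\log g$ has drift $O((g+1+\varepsilon)/N)$ and bracket density $O((1+\varepsilon)/N)$. Thus

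$$\sup_{u\le s\le t}|\log(g_s/g_u)|=o_P(1),\qquad\frac{g_u}{Nh_u}=\frac{\max(1,g_u)}N=o_P(1).\tag{4.6}$$

We may therefore stop all integrals when $g_s$ leaves $[g_u/2,2g_u]$.

*Step 2: nearby characteristics merge.* Let $v$ lie in a disc of small fixed radius centred at $w(t)$. Let $v(s)=\varphi_{s,t}(v)$ be the corresponding characteristic of $\mu^\circ$. By Lemma 2.2(a), $v(s)$ stays in a fixed compact convex set $\mathcal K'$, and

$$|v(u)-w(u)|\le Ce^{-cn}.$$

The resolvent identity gives $A(v)=A(w)(1+(v-w)K(v))$, and a similar formula for $B$. Hence, throughout $\mathcal K'$,

$$\|A_s\|_2^2+\|B_s\|_2^2+\|R_s'\|_1+\|R_s''\|_1\le Cg_s .$$

Integrating (3.8) now gives

$$R_t(v)=R_u(w(u))+\mathcal M(v)+\mathcal E(v),\qquad\sup_v\|\mathcal E(v)\|_1\le\big(Ce^{-cn}+O_P(N^{-1})\big)g_u,\tag{4.7}$$

where $\mathcal M(v)$ is the stochastic integral. By (3.1), for any matrix $X$ known at time $u$,

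$$\mathbb E\big(\|\mathcal M(v)\|_2^2\mid\mathcal F_u\big)\le\frac{Cng_u^2}N,\qquad\mathbb E\big(|\operatorname{tr}X\mathcal M(v)|^2\mid\mathcal F_u\big)\le\frac{Cn\|X\|^2g_u^2}N.\tag{4.8}$$

For $v=w(t)$, the term $Ce^{-cn}$ is absent from (4.7). Consequently

$$\|R_t-R_u\|_2=O_P(g_uN^{-1/2}),\qquad\|X_k(t)-X_k(u)\|_2=O_P(h_u^{k-2}g_uN^{-1/2}).\tag{4.9}$$

*Step 3: differentiate in $v$.* The first term on the right of (4.7) does not depend on $v$. Cauchy's formula therefore gives

$$R_t^{(j)}=\mathcal M_j+\mathcal E_j\qquad(j=1,2),$$

where $\mathcal E_j$ obeys the bound in (4.7) and $\mathcal M_j$ obeys (4.8).

Write $X_k(t)=X_k(u)+(X_k(t)-X_k(u))$. By (4.8), (4.9) and (4.6),

$$\operatorname{tr}X_k(t)\mathcal M_j=g_uh_u^{k-1}\,O_P\Big(\frac1{\sqrt N}+\frac{g_u}{Nh_u}\Big)=o_P(g_uh_u^{k-1}).$$

Also $|\operatorname{tr}X_k(t)\mathcal E_j|\le h_t^{k-1}\|\mathcal E_j\|_1$. Thus $\theta_{kj}\le Ce^{-cn}+o_P(1)$.

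Finally, $\|R'\|_2^2\le\|R'\|_2\|\mathcal M_1\|_2+\|R'\|\,\|\mathcal E_1\|_1$. This implies

$$\|R_t'\|_2^2\le\|\mathcal M_1\|_2^2+Ch_t\|\mathcal E_1\|_1,$$

so $\theta_0\le Ce^{-cn}+o_P(1)$ as well. Since $n$ is arbitrary, (H2) follows. This completes the proof of Proposition 4.1. ∎

## 5. The metallic regime

This section and Section 7 use only Proposition 4.1 and its consequence (4.5). They therefore apply to (1.2) as well, for every real $\beta\ge1$.

Let

$$c_k=\int_0^1\frac{T^{k-1}\,dT}{2\sqrt{1-T}}=\frac{4^k}{2k\binom{2k}k},\qquad c_1=1,\quad c_2=\frac23,\quad c_3=\frac8{15}.$$

For $z=\sin^2\phi$, the series for $\arcsin^2$ gives $\sum c_kz^k/k=\phi^2$. Differentiation gives $\sum c_kz^k=\phi\tan\phi$. Since $\phi^2+(1-z^{-1})(\phi\tan\phi)^2=0$, comparing coefficients yields

$$c_k+k\sum_{i+j=k}c_ic_j-k\sum_{i+j=k+1}c_ic_j=0.\tag{5.1}$$

**Lemma 5.1.** If $\tau\to0$ and $\tau/\tau_0\to\infty$, then $x_k:=\tau p_k\to c_k$ in every $L^p$.

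*Proof.* Since $0\le x_k\le x_1$, all moments are bounded by (4.5). The same estimate proves the case $k=1$.

For $k\ge2$, use the time $\log\tau$. By (4.1) and (4.2), $x_k$ has drift

$$x_k+k\sum_{i+j=k}x_ix_j-k\sum_{i+j=k+1}x_ix_j+O(\tau x_1+\varepsilon x_1^2)$$

and bracket density $O(\tau^2(1+\varepsilon)x_1)$.

Fix $r>0$. Every time in $[e^{-r}\tau,\tau]$ satisfies the hypotheses of the lemma. By induction, (5.1) and (H2), the drift on this interval is $-(2k-1)(x_k-c_k)$ plus a term tending to zero in $L^1$. Hence

$$\limsup\mathbb E|x_k(\tau)-c_k|\le Ce^{-(2k-1)r}.$$

Now let $r\to\infty$. ∎

*Proof of Theorem 2 and Corollary 5.* Here $\tau_*\to0$ and $\tau_*/\tau_0\to\infty$. Lemma 5.1 gives $p_k/g\to c_k$ in probability. Polynomial approximation then proves the statement about $f$.

Since $g+\tau^{-1}=2\tau^{-1}+\delta$, equation (4.4) integrates to

$$\delta(\tau_*)=\int_{\tau_0}^{\tau_*}\frac{\tau^2}{\tau_*^2}\big(-\delta^2-\kappa p_2+e_1\big)d\tau+\int_{\tau_0}^{\tau_*}\frac{\tau^2}{\tau_*^2}\,dM_1 .$$

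Substitute $\tau=u\tau_*$ and use dominated convergence. The term $\delta^2$ contributes $O(\tau_*)$ in $L^1$. The term $e_1$ contributes $o(1)$ by (H2). By Lemma 5.1, the first integral therefore tends in $L^1$ to

$$-\kappa c_2\int_0^1u\,du=-\frac\kappa3=\frac{\beta-2}{3\beta}.$$

In the same way, the bracket of the second integral tends in $L^1$ to

$$\frac4\beta(c_2-c_3)\int_0^1u^3\,du=\frac2{15\beta}.$$

The central limit theorem for continuous martingales gives convergence in distribution. The bound (4.5) gives convergence of all moments.

For (1.2) we have $\tau_*=1/N+s/(N+\kappa)$, so $1/\tau_*=N/(1+s)+O(1/s)$. This proves the corollary. ∎

## 6. The localized regime

We prove Theorem 4. Here $N\to\infty$ and $\tau_*\sim L/(N\ell)\to\infty$. Call a process $Z$ *negligible* if

$$\frac1{\tau_*}\int_1^{\tau_*}\mathbb E|Z|\,d\tau\to0.$$

By (H2), $\varepsilon$ is negligible.

*Step 1: $g$ is negligible.* Since $\kappa\ge-1/2$ and $p_2\le g^2$, the drift of $\log(1+g)$ is at most

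$$-\frac{g^2}{2(1+g)}+\varepsilon.$$

The process $\log(1+g)$ is nonnegative and has bounded mean at $\tau=1$. So $g^2/(1+g)$ is negligible. For each $r>0$ we have $g\le r+C_rg^2/(1+g)$. Hence $g$ is negligible.

*Step 2: one channel carries the current.* Put

$$\pi_i=T_i/g,\qquad y=\sum_i\pi_i^2=p_2/g^2,\qquad Y=1-y.$$

By (4.1), (4.2) and Itô's formula, the drift and bracket density of $Y$ equal, up to errors $O(g+\varepsilon)$,

$$\mathfrak b=-2Y-\frac4\beta\Big(y+3y^2-4\sum_i\pi_i^3\Big),\qquad\mathfrak a=\frac{16}\beta\sum_i\pi_i^2(\pi_i-y)^2 .$$

When $Y>0$, set $\alpha_i=(1-\pi_i)/Y$. Then $\sum\pi_i\alpha_i=1$. Also $\alpha_i\ge\frac12$, because $Y\le1-\pi_i^2$. Using $\pi_i-y=Y(1-\alpha_i)$, we find

$$\frac{\mathfrak b}Y-\frac{\mathfrak a}{2Y^2}=-2+\frac4\beta\sum_i\pi_i^2(1-2\alpha_i^2)\le-2+\frac{2y}\beta\le-2Y,\qquad\frac{\mathfrak a}{Y^2}\le\frac{64}\beta.$$

Given $r>1$, choose a smooth function $f$ such that

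* $0\le f'\le1$ and $|f''|\le1/r$,
* $f'=1$ on $[-r,0]$ and $f'=0$ on $(-\infty,-3r]$.

Then $f(\log Y)$ extends to a smooth bounded function of $Y\in[0,1]$. Its drift is at most

$$-2Y+2e^{-r}+C/r+C_r(g+\varepsilon).$$

Take expectations and average over $[1,\tau_*]$. Passing to the limit and then letting $r\to\infty$ shows that $Y$ is negligible.

*Step 3: the decay rate.* The process $\log(\tau g)$ vanishes at $\tau_0$. It has bracket density $O(1+\varepsilon)$ and drift

$$\frac1\tau-g-\frac{\kappa p_2}g-\frac2\beta\,\frac{p_2-p_3}{g^2}+O(\varepsilon).$$

On $[\tau_0,1]$, this drift is bounded in $L^1$ by (4.5). On $[1,\tau_*]$, it equals $-2/\beta+O(\tau^{-1}+Y+g+\varepsilon)$. Thus $\tau_*^{-1}\log g\to-2/\beta$ in $L^1$. This is the first claim.

For the second claim we use the standard polar decomposition [4, §I.C]. After changes of basis in the two leads, which do not depend on $L$, the product of the transfer matrices has singular values $e^{\pm x_i}$ with $T_i=\cosh^{-2}x_i$.

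For fixed $N$, the multiplicative ergodic theorem therefore gives $L^{-1}\log g\to-2\Lambda_N$ almost surely. Choose $L_N\ge N^2$ so large that

$$|L_N^{-1}\log g+2\Lambda_N|\le N^{-2}$$

with probability at least $1/2$. The first claim, applied with $L=L_N$, gives $N\ell\Lambda_N\to1/\beta$. ∎

## 7. The crossover

We prove Theorem 3. Let $N\to\infty$ with the terminal time tending to $\hat\tau\in(0,\infty)$, either for the wire or for (1.2). We show that all subsequential limits, from either model, have the same law at time $\hat\tau$.

### 7.1 Limit points

Encode a configuration by the measure

$$\varpi=\sum_iT_i\delta_{T_i}+\Big(g-\sum_iT_i\Big)\delta_0\quad\text{on }[0,1],\qquad p_k=\int x^{k-1}\,d\varpi .$$

We now allow infinite decreasing sequences $(T_i)$ and any $g\ge\sum T_i$. Since $T_i\le g/i$, convergence of all $p_k$ is equivalent to convergence of $g$ and of each $T_i$. The sets $\{g\le C\}$ are compact.

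By (4.5) and (H1), the drifts and bracket densities in (4.1) are bounded in every $L^p$, locally uniformly on $(0,\hat\tau]$. Hold each process constant after its terminal time. Kolmogorov's criterion then gives tightness.

By (H2) and uniform integrability, every limit point is a continuous process satisfying (4.1) with zero errors. It also satisfies (4.5). By Lemma 5.1, $\tau p_k\to c_k$ in probability as $\tau\to0$. Since $2c_3-c_2=2/5>0$, it follows that

$$\#\{i:T_i>\tfrac12\}\ge2p_3-p_2\to\infty\quad\text{in probability as }\tau\to0.\tag{7.1}$$

Let $f\in C^2[0,1]$ with $f(0)=0$, and put $F=(1-x)f'$. The process $\int x^{-1}f(x)\,d\varpi$ has drift

$$\iint\frac{F(x)-F(y)}{x-y}\,\varpi(dx)\varpi(dy)+\kappa\int xF'(x)\,\varpi(dx).\tag{7.2}$$

The bracket density for two such functions is $\frac4\beta\int x(1-x)f_1'f_2'\,d\varpi$. For monomials these statements are (4.1). The general case follows by polynomial approximation in $C^2$.

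### 7.2 The particles do not collide

Call a configuration *degenerate* if two positive particles coincide or some particle equals $1$.

Fix a time $\rho>0$ and an open interval $I$ with positive rational endpoints different from $1$. A *window* is the period from $\rho$ until a particle first occupies an endpoint of $I$. During a window, the number $j$ of particles in $I$ is constant.

By localization, (7.2) applies to $f1_I$. It shows that the power sums of these $j$ particles have the drifts and brackets of the $j$-particle system (1.2), with the additional single-particle drift

$$U(x)=2x(1-x)\int_{y\notin I}\frac{\varpi(dy)}{x-y}.$$

Consider the two polynomials in these power sums

$$Q_1=\sum_i(1-T_i),\qquad Q_2=\sum_{i<l}(T_i-T_l)^2 .$$

Each is nonnegative and satisfies $d\langle Q\rangle\le CQ\,d\tau$. By the occupation formula, its local time at zero vanishes. Tanaka's formula then shows that its drift integrates to zero over the times when $Q=0$.

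When $Q_1=0$, the drift of $Q_1$ is $j(j-1+2/\beta)$. When all $j$ particles equal $x$, the drift of $Q_2$ is

$$2j(j-1)(j+2/\beta)\,x^2(1-x).$$

The first expression is positive for $j\ge1$. The second is nonnegative, and is positive for $j\ge2$ and $0<x<1$.

Every degeneracy occurs inside a window, with rational starting time, that contains only the particles involved. Hence the degenerate times have Lebesgue measure zero, almost surely. By Fubini's theorem, there is a countable dense set of times $\rho$ at which the configuration is almost surely nondegenerate.

Consider a window starting at such a $\rho$. Until the first degeneracy in $I$, test functions supported near single particles show that these particles solve (1.2) with the extra drift $U(T_i)$. This drift is the diffusion coefficient times a locally bounded process. Girsanov's theorem removes it locally, and Butz's theorem then excludes a degeneracy within the window. So almost surely there are no degenerate times.

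It follows that, as long as $T_n>0$, the top $n$ particles solve the $n$-particle system (1.2), driven by independent Brownian motions $W_i$, with the additional drifts

$$2T_i(1-T_i)\int_{[0,T_n)}\frac{\varpi(dy)}{T_i-y}\ \ge0.\tag{7.3}$$

### 7.3 The initial condition is forgotten

Fix $n$ and a small $\rho>0$, and let $\Omega=\{T_n(\rho)>\frac12\}$. By (7.1), $\mathbb P(\Omega)\to1$ as $\rho\to0$. Off $\Omega$, and after any time at which $T_n$ vanishes, continue $W_1,\dots,W_n$ by independent Brownian motions.

Let $Z$ solve the $n$-particle system (1.2) with these same Brownian motions. Start it at time $\rho$ from a fixed point of the chamber with coordinates in $(\frac14,\frac12)$. The law of $Z$ does not depend on the limit point. Put $g_Z=\sum Z_i$.

*Comparison.* We claim that on $\Omega$,

$$Z_i\le T_i\qquad\text{for }i\le n\text{ and }\rho\le\tau\le\hat\tau.\tag{7.4}$$

Stop when either $n$-vector leaves a compact convex subset of the chamber. On that subset the coefficients of (1.2) are Lipschitz, and the $i$th drift is increasing in every other coordinate.

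By Tanaka's formula and (7.3), the process $\sum_i(Z_i-T_i)^+$ has drift at most a constant times itself. It starts at zero, so it vanishes by Gronwall's inequality. Now exhaust the chamber by such subsets. There are no degeneracies, and $T_n\ge Z_n>0$. This proves (7.4).

*Contraction.* On $\Omega$ put $\Delta=g-g_Z\ge0$. By (7.4),

$$0\le p_k-\sum_iZ_i^k\le k\Delta,\qquad0\le g-\sum_iT_i\le\Delta.\tag{7.5}$$

Since $\Psi_1=-g^2-\kappa p_2$ and $\kappa>-1$, the drift of $\Delta$ is at most $-(g+g_Z-2)\Delta$. Thus

$$\Delta(\tau)\exp\int_\rho^\tau(g+g_Z-2)$$

is a nonnegative local supermartingale. Its initial value is at most $g(\rho)$.

In the following estimates, $O_P$ is uniform in $n$, in $\rho$ and in the limit point. By (4.5),

$$g(\rho)=O_P(1/\rho),\qquad\exp\Big(-\int_\rho^{\hat\tau}g\Big)=O_P(\rho).$$

The process $\log g_Z$ has drift $-g_Z+O(1)$ and bracket density $O(1)$. Also $g_Z(\rho)\ge n/4$, and $g_Z\le g$ on $\Omega$. So on $\Omega$,

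$$\exp\Big(-\int_\rho^{\hat\tau}g_Z\Big)=O_P\Big(\frac{g_Z(\hat\tau)}{g_Z(\rho)}\Big)=O_P(1/n).$$

Combining these bounds gives $1_\Omega\,\Delta(\hat\tau)=O_P(1/n)$.

*Conclusion.* Given two limit points, take $n$ large and then $\rho$ small. By (7.5), both laws of $(p_k(\hat\tau))_{k\ge1}$ are arbitrarily close to the law of the power sums of $Z(\hat\tau)$. Hence the two laws are equal.

The second inequality in (7.5) shows that $g=\sum T_i$ almost surely at time $\hat\tau$. For nonnegative sequences, coordinatewise convergence together with convergence of the sums implies convergence in $l^1$. This proves Theorem 3. ∎
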